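\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[On $L^p$-improving in arbitrary codimension]{On $L^p$-improving for averages associated to algebraic submanifolds of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp $L^p-L^q$ estimates, endpoints included, for convolution with the affine invariant measure on a real algebraic submanifold of $\R^d$ of any dimension and codimension. The bounds depend only on $d$ and the degree. In particular, at the critical exponent Oberlin's curvature condition is sufficient as well as necessary. We also obtain weighted estimates for submanifolds on which this measure vanishes identically.
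\end{abstract}

\maketitle

\section{Introduction}

We study the gain of integrability under convolution with a measure carried by a $k$-dimensional submanifold of $\R^d$, where $k$ is arbitrary and the curvature may degenerate.

For hypersurfaces with nonvanishing Gaussian curvature the answer is due to Littman \cite{L} and Strichartz \cite{Str}. For the moment curve it is due to Christ \cite{C}, up to two endpoints. Degenerate convex hypersurfaces were studied by Iosevich, Sawyer and Seeger \cite{ISS}. Dendrinos and Zimmermann \cite{DZ} treated mixed homogeneous polynomial surfaces in $\R^3$, and Schwend \cite{Sch} completed their results. Both of the last two articles rest on one weighted inequality of Oberlin \cite{O00} and Gressman \cite{G13}: convolution with affine surface measure on a polynomial hypersurface maps $L^{(d+1)/d}$ to $L^{d+1}$, with norm controlled by the degree. The analogue for affine arclength on polynomial curves was proved by Oberlin \cite{O02} and by Dendrinos, Laghi and Wright \cite{DLW} in low dimensions, and by Stovall \cite{Sto} in general.

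For $1<k<d-1$ much less is known, and most results concern special quadratic surfaces \cite{DG,R,O08,G21}. Gressman \cite{G19} constructed an affine invariant measure for every $k$, and showed that on polynomial submanifolds it is essentially the largest measure satisfying Oberlin's condition $\nu(R)\lesssim|R|^{\theta}$ for all parallelepipeds $R$, with the best possible $\theta$. That condition is necessary for a convolution estimate, and it is natural to ask whether it is sufficient. The closest results are also due to Gressman. He gave a testing criterion for Radon-like operators on one line of exponents \cite{GT}, and used it to characterise the maximally nondegenerate operators of quadratic type \cite{G23}. In \cite{G24} he verified the criterion for further families, including monomial models, through weighted sublevel set estimates based on geometric invariant theory.

Our aim is to prove the convolution estimates for Gressman's measure on all algebraic submanifolds, in the full range and uniformly. As observed in \cite{DZ}, an affine invariant weight can vanish identically on a submanifold which still has nontrivial $L^p-L^q$ bounds. Our second theorem supplies nonzero weights in such cases.

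\section{Statements of results}

Let $1\le k<d$. A {\it Nash submanifold of complexity at most $N$} is an embedded $C^\infty$ submanifold of $\R^d$ which is a Boolean combination of at most $N$ polynomial equations and inequalities of degree at most $N$. Graphs of polynomial maps are examples. Throughout, $S$ is such a submanifold, of dimension $k$.

Let $\Phi$ be a local parametrisation of $S$ and $u=\Phi(t)$. We identify $T_uS$ with $\R^k$ by means of $D\Phi(t)$. The {\it osculating space} $O_j(u)$ is the span of the partial derivatives of $\Phi$ at $t$ of orders $1,\dots,j$, and $O_0(u)=\{0\}$. A {\it type} is a sequence of positive integers $(d_1,\dots,d_m)$ with $d_1=k$ and sum $d$. We say that $S$ {\it admits} this type if
\[
\dim O_j(u)\le d_1+\dots+d_j\qquad(u\in S,\ 1\le j\le m),
\]
and we put
\[
Q=\sum_{j=1}^m jd_j.
\]
The {\it standard type} is the one with $d_j=\binom{k+j-1}{j}$ for $j<m$ and $d_m\le\binom{k+m-1}{m}$. Every $S$ admits it. If $S$ is connected and not contained in a hyperplane, it also admits the type given by the generic dimensions of its own osculating spaces.

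Fix a type admitted by $S$. For a basis $a=(a_1,\dots,a_k)$ of $T_uS$, let $|a|$ be the $k$-dimensional volume that it spans. For a word $I=(i_1,\dots,i_j)$ in the letters $1,\dots,k$, let $D_a^I\Phi=D^j\Phi(t)(a_{i_1},\dots,a_{i_j})$. A $d$-tuple of words is {\it admissible} if the first $d_1$ words have length $1$, the next $d_2$ have length $2$, and so on. Set
\[
\Delta(a)=\Big(\sum_{(I_1,\dots,I_d)\ \text{admissible}}\det\big(D_a^{I_1}\Phi,\dots,D_a^{I_d}\Phi\big)^2\Big)^{1/2}.
\]
This does not depend on $\Phi$ (see Section \ref{flag}), and it is homogeneous of degree $Q$ in $a$. The {\it affine measure} of $S$ is
\begin{equation}\label{defmu}
d\mu_S=\rho\,d\cH^k,\qquad \rho(u)=\inf_a\frac{\Delta(a)^{k/Q}}{|a|}.
\end{equation}
The function $\rho$ is upper semicontinuous. An invertible affine map of determinant $J$ carries $\mu_S$ to $|J|^{-k/Q}$ times the affine measure of the image. For the standard type, $\mu_S$ is the measure of \cite{G19}. Up to a constant factor, it is affine arclength if $k=1$ and affine surface measure if $k=d-1$.

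Our main theorem is the following.

\begin{theorem}\label{main}
Let $S$ be a $k$-dimensional Nash submanifold of $\R^d$ of complexity at most $N$, and let $\mu_S$ be its affine measure for the standard type. If $(\frac1p,\frac1q)$ lies on the closed line segment joining
\[
P=\Big(\frac dQ,\frac{d-k}Q\Big)\qquad\text{and}\qquad P^*=\Big(1-\frac{d-k}Q,\,1-\frac dQ\Big),
\]
then
\[
\|f*\mu_S\|_{L^q(\R^d)}\le C\|f\|_{L^p(\R^d)},
\]
where $C$ depends only on $d$ and $N$.
\end{theorem}

No curvature hypothesis is made, and $S$ need not be bounded. For example, let $k=2$ and $d=6$. The standard type is $(2,3,1)$ and $Q=11$. The measure $\mu_S$ is comparable to $|\delta(t)|^{1/22}dt$, where $\delta(t)$ is the discriminant of the binary cubic
\[
v\longmapsto\det\big(\partial_1\Phi,\partial_2\Phi,\partial_1^2\Phi,\partial_1\partial_2\Phi,\partial_2^2\Phi,\partial_v^3\Phi\big).
\]
The endpoints are $(\frac6{11},\frac4{11})$ and $(\frac7{11},\frac5{11})$.

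To treat submanifolds on which this measure vanishes, we allow an arbitrary type and a smaller gain. For $0<\theta\le k/Q$ let
\[
\rho_\theta(u)=\inf\Big\{\frac{\Delta(a)^\theta}{|a|}:\ a\text{ is a basis of }T_uS\text{ with all }|a_i|\le1\Big\}.
\]
By homogeneity, $\rho_{k/Q}=\rho$.

\begin{theorem}\label{second}
Let $S$ be a $k$-dimensional Nash submanifold of $\R^d$ of complexity at most $N$, and fix any type admitted by $S$. Let $0<\theta\le k/Q$ and $\frac1p=\frac{1+\theta}2$. If $\theta<k/Q$, assume that $S\subseteq[-1,1]^d$. Then
\[
\|f*(\rho_\theta\,\cH^k|_S)\|_{L^{p'}(\R^d)}\le C\|f\|_{L^p(\R^d)},
\]
where $C$ depends only on $d$ and $N$.
\end{theorem}

If the osculating spaces at $u$ have the dimensions prescribed by the type, then $\Delta(a)\gtrsim|a|^Q$ for bounded $a$, so $\rho_\theta(u)>0$ for $\theta\le1/Q$. Hence Theorem \ref{second} gives a nontrivial estimate on every submanifold with a component not contained in a hyperplane.

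Both the weight and the range in Theorem \ref{main} are best possible. Let $\cT$ be the set of $(\frac1p,\frac1q)\in[0,1]^2$ satisfying
\begin{equation}\label{c1}
\frac1q\le\frac1p,\qquad\frac dq\ge\frac{d-k}p,\qquad\frac{d-k}q\ge\frac dp-k,
\end{equation}
\begin{equation}\label{c2}
\frac1q\ge\frac1p-\frac kQ.
\end{equation}
It is the convex hull of $(0,0)$, $(1,1)$, $P$ and $P^*$.

\begin{corollary}\label{sharp}
\begin{itemize}
\item[(a)] Let $(p,q)$ be as in Theorem \ref{main}, or as in Theorem \ref{second} with $\theta=k/Q$ and $q=p'$. For every nonnegative Borel measure $\nu$ concentrated on $S$,
\[
\|f\mapsto f*\nu\|_{L^p\to L^q}\ \sim\ \sup_R\frac{\nu(R)}{|R|^{k/Q}}\ \sim\ \inf\{c:\nu\le c\mu_S\}.
\]
Here $R$ ranges over all parallelepipeds, and the constants depend only on $d$ and $N$.
\item[(b)] For the standard type, let $K\subseteq S$ be compact with $\mu_S(K)>0$. Convolution with $\mu_S|_K$ is bounded from $L^p$ to $L^q$ if and only if $(\frac1p,\frac1q)\in\cT$.
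\end{itemize}
\end{corollary}

We give three applications. The first is a case where the standard affine measure vanishes as soon as $n\ge3$. Complex curves in $\C^3$ were studied by Meade \cite{M}.

\begin{corollary}\label{complex}
Let $n\ge2$, let $\Gamma:\C\to\C^n$ be a holomorphic polynomial map, and let $L=\det(\Gamma',\dots,\Gamma^{(n)})$. Convolution with the image under $\Gamma$ of $|L(z)|^{4/(n(n+1))}d\cH^2(z)$ is bounded from $L^p$ to $L^q$ for $(\frac1p,\frac1q)$ on the closed segment joining $(\frac2{n+1},\frac{2(n-1)}{n(n+1)})$ to its dual point. The bound depends only on $n$ and the degree of $\Gamma$.
\end{corollary}

The other two concern the unweighted operator
\[
\mathcal Af(x)=\int_{[-1,1]^k}f(x-\Phi(t))\,dt,\qquad\Phi(t)=(t,\varphi_1(t),\dots,\varphi_{d-k}(t)).
\]
We write $\sigma$ for the measure with $\mathcal Af=f*\sigma$.

\begin{corollary}\label{tdi}
Suppose that the components of $\Phi$ are linearly independent homogeneous polynomials of positive degree which, together with the constants, span a translation invariant space. Let $0<\theta<1$ and $\frac1p=\frac{1+\theta}2$. Then $\mathcal A$ is bounded from $L^p$ to $L^{p'}$ if and only if $\sigma(R)\lesssim|R|^\theta$ for all parallelepipeds $R$.
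\end{corollary}

\begin{corollary}\label{mixed}
Let $\kappa\in(0,\infty)^k$, and suppose that the $\varphi_i$ are polynomials with $\varphi_i(r^{\kappa_1}t_1,\dots,r^{\kappa_k}t_k)=r^{e_i}\varphi_i(t)$ for $r>0$, where $e_i>0$. Put $|\kappa|=\sum\kappa_i$ and $W=|\kappa|+\sum e_i$. Assume that, for the standard type, $\rho$ is locally bounded below on $\Phi(\R^k\setminus\{0\})$. Then $\mathcal A$ is bounded from $L^p$ to $L^q$ if $(\frac1p,\frac1q)\in\cT$ and $\frac1p-\frac1q<\frac{|\kappa|}W$. It is unbounded if $(\frac1p,\frac1q)\notin\cT$ or $\frac1p-\frac1q>\frac{|\kappa|}W$.
\end{corollary}

For $k=2$ and $d=3$, the number $|\kappa|/W$ is the exponent $1/(d_h+1)$ of \cite{DZ}. All our constants depend on the complexity, and we claim nothing for non-algebraic submanifolds. Nor do we claim that $\rho_\theta$ is maximal when $\theta<k/Q$.

The proofs estimate $\int (f*\mu_S)h$ through a pointwise inequality. Guth's visibility construction \cite{Gu}, in the form developed by Zhang \cite{Z} and Gressman \cite{GT}, attaches to each of $f$ and $h$ a field of scalar products in which all varieties of bounded degree have bounded volume. We use both fields at once, and add to each the metric that measures the motion of the osculating flag of $S$ in the other. Differentiating the flag, as in the classical Pl\"ucker formulas \cite{GH}, bounds a mixed version of $\Delta$ from above. A convexity argument of Kempf--Ness type \cite{KN} bounds it from below by the weight. The use of two fields is what gives Theorem \ref{second}, whose exponents are in general off the line treated in \cite{GT}.

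We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. In Sections \ref{prelim}--\ref{vertex}, $C$ depends only on $d$ and the complexities involved. For a nonnegative quadratic form $G$ on a subspace $T\subseteq\R^d$, $\vol G$ is the square root of its determinant in a Euclidean orthonormal basis of $T$. It equals $1$ if $T=\{0\}$. We use the following standard facts of real algebraic geometry \cite{BCR}. A set defined by a fixed first-order formula, with arbitrary real parameters, from sets of bounded complexity has bounded complexity. A finite set of bounded complexity has bounded cardinality. A set of bounded complexity has a cell decomposition of bounded complexity.

Section \ref{nec} contains the necessary conditions, Section \ref{prelim} the volume estimate, and Section \ref{flag} the two pointwise inequalities. Theorems \ref{second} and \ref{main} are proved in Sections \ref{dual} and \ref{vertex}, and the corollaries in Section \ref{cors}. The final section compares $\rho$ with an auxiliary weight that appears in Section \ref{flag}.

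\section{Necessary conditions}\label{nec}

The first two lemmas are essentially contained in \cite{O00} and \cite{G19}. We include the proofs because we need arbitrary types.

\begin{lemma}\label{box}
If $\nu\ge0$ and $\|f*\nu\|_q\le A\|f\|_p$ for all $f$, then $\nu(R)\le2^dA|R|^{1/p-1/q}$ for every parallelepiped $R$.
\end{lemma}

\begin{proof}
Take $f=\1_{R-R}$. Then $f*\nu\ge\nu(R)$ on $R$, and $|R-R|=2^d|R|$.
\end{proof}

\begin{lemma}\label{maximal}
Let $\nu\ge0$ be concentrated on $S$, and suppose that $\nu(R)\le A|R|^\theta$ for all parallelepipeds. If $\theta>k/Q$, then $\nu=0$. If $\theta=k/Q$, then $\nu\le C_dA\mu_S$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a local parametrisation and $v$ a basis of $\R^k$. Put $a=D\Phi(t)v$ and $B(t,\delta)=\{t+\sum s_iv_i:|s_i|\le\delta\}$. By Taylor's theorem, for small $\delta$ every element of $\Phi(B(t,\delta))-\Phi(t)$ is a linear combination, with coefficients in $[-1,1]$, of the vectors
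\[
\delta^{|I|}D_a^I\Phi\quad(1\le|I|\le m),\qquad M\delta^{m+1}\mathbf e_i\quad(1\le i\le d).
\]
Here the $\mathbf e_i$ form the standard basis and $M>0$ does not depend on $\delta$. Choose $d$ of these vectors whose determinant has the largest absolute value. By Cramer's rule, each of the others is a combination of the chosen ones with coefficients in $[-1,1]$. So $\Phi(B(t,\delta))$ lies in a parallelepiped $R$ whose volume is at most $C_d$ times that absolute value.

Call the exponent of $\delta$ the order of a vector. For $j\le m$, at most $d_1+\dots+d_j$ of the chosen vectors have order at most $j$, since they are independent. The sum of their orders is therefore at least $Q$, with equality only if, after reordering, they come from an admissible tuple. Hence
\[
|R|\le C_d\,\delta^Q\big(\Delta(a)+O(\delta)\big).
\]
Consequently, at every $t$,
\[
\limsup_{\delta\to0}\frac{\nu(\Phi(B(t,\delta)))}{|B(t,\delta)|}\le
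\begin{cases}
0,&\theta>k/Q,\\
C_dA\,\Delta(a)^{k/Q}|\det v|^{-1},&\theta=k/Q.
\end{cases}
\]
By the differentiation theorem for Radon measures, the pull-back of $\nu$ is absolutely continuous and its density obeys the same bound. In the second case this says that $d\nu\le C_dA\Delta(a)^{k/Q}|a|^{-1}d\cH^k$. It remains to take the infimum over rational $v$.
\end{proof}

\begin{lemma}\label{ball}
Let $\nu\ne0$ be a finite nonnegative measure supported in a compact subset of $S$. If convolution with $\nu$ is bounded from $L^p$ to $L^q$, then \eqref{c1} and \eqref{c2} hold.
\end{lemma}

\begin{proof}
Lemmas \ref{box} and \ref{maximal} give \eqref{c2}. Lemma \ref{box} with large cubes gives the first inequality in \eqref{c1}. Now let $f$ be the indicator of a ball of small radius $\delta$. Then $\|f*\nu\|_1\sim\delta^d$, and $f*\nu$ is supported in a set of measure $O(\delta^{d-k})$. By H\"older's inequality, $\delta^{k+(d-k)/q}\lesssim\|f*\nu\|_q\lesssim\delta^{d/p}$. This gives the third inequality in \eqref{c1}, and the second follows by duality.
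\end{proof}

\section{A preliminary estimate}\label{prelim}

For a polynomial map $\pi:\R^d\to\R^{d-l}$, let $\Sigma_\pi$ be the set of its zeros at which $D\pi$ has rank $d-l$, and let $\deg\pi$ be the product of the degrees of its components. For a basis $\omega$ of $\R^d$, let $\|d\pi\|_\omega$ be the norm of $d\pi_1\wedge\dots\wedge d\pi_{d-l}$ with respect to the scalar product in which $\omega$ is orthonormal. We omit the subscript for the standard basis. We quote \cite[Lemma 1]{GT}.

\begin{lemma}[Guth, Zhang, Gressman]\label{vis}
Let $\psi\ge0$ be an integrable Borel function on $B=[-R,R)^d$, where $R$ is a positive integer. There are a Borel field of bases $\omega^x$, $x\in B$, with $|\det\omega^x|=1$, and a Borel function $\tilde\psi\ge0$ equal to $\psi$ almost everywhere, such that
\[
\int_{\Sigma_\pi\cap B}\tilde\psi(x)^{l/d}\,\frac{\|d\pi(x)\|_{\omega^x}}{\|d\pi(x)\|}\,d\cH^l(x)\le C_d\,(\deg\pi)\Big(\int_B\psi\Big)^{l/d}
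\]
for all $1\le l\le d-1$ and all polynomial maps $\pi:\R^d\to\R^{d-l}$.
\end{lemma}

Since $|\det\omega^x|=1$, the quotient in the integrand is the volume, measured in the scalar product of $\omega^x$, of a Euclidean orthonormal basis of $T_x\Sigma_\pi$. Suppose that $\int\psi=1$. Let $g_x$ be $\tilde\psi(x)^{2/d}$ times that scalar product for $x\in B$, and let $g_x=0$ otherwise. Then each $g_x$ is zero or positive definite, and
\begin{equation}\label{field}
\vol g_x=\tilde\psi(x),\qquad\int_{\Sigma_\pi}\vol\big(g_x|_{T_x\Sigma_\pi}\big)\,d\cH^l(x)\le C_d\deg\pi.
\end{equation}
The next lemma shows that the volume stays bounded when we add squares of differentials of bounded semialgebraic functions.

\begin{lemma}\label{crofton}
Let $g$ be as in \eqref{field}. Let $V\subseteq\R^d$ be a $k$-dimensional Nash submanifold, and let $\Psi_1,\dots,\Psi_M:V\to[-1,1]$ be smooth semialgebraic functions. Then
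\[
\int_V\vol\Big(g_x|_{T_xV}+\sum_{i=1}^M(d\Psi_i)^2\Big)\,d\cH^k(x)\le C,
\]
where $C$ depends only on $d$, $M$ and the complexities of $V$ and of the graphs of the $\Psi_i$.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{nash}
\int_{V'}\vol\big(g_x|_{T_xV'}\big)\,d\cH^l(x)\lesssim1
\end{equation}
for every Nash submanifold $V'$ of dimension $l\le k$ and bounded complexity. For $l=0$ this is the bound on the cardinality of $V'$.

Let $l\ge1$. We may restrict to the open part of $V'$ on which the projection to a fixed set of $l$ coordinates $x'$ is a local diffeomorphism. For each remaining coordinate $x_i$, the projection of $V'$ to $(x',x_i)$ has bounded complexity and empty interior. It therefore lies in the zero set of a nonzero polynomial $P_i(x',x_i)$ of bounded degree. For $\cH^l$-almost every $x\in V'$, none of the polynomials $P_i(x',\cdot)$ vanishes identically. At such a point there are integers $r_i\ge0$ with $\partial_i^{r_i}P_i(x)=0$ and $\partial_i^{r_i+1}P_i(x)\ne0$. Thus $x\in\Sigma_\pi$ for $\pi=(\partial_i^{r_i}P_i)_i$. There are boundedly many such maps $\pi$, and the tangent spaces of $V'$ and $\Sigma_\pi$ agree almost everywhere on their intersection. So \eqref{nash} follows from \eqref{field}.

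For $L\subseteq\{1,\dots,M\}$ write $\Psi_L=(\Psi_i)_{i\in L}$ and $\xi_L=\bigwedge_{i\in L}d\Psi_i$, with $\xi_\emptyset=1$. Write $g_x|_{T_xV}$ as a sum of squares of linear forms and apply the Cauchy--Binet formula. Grouping the terms according to the $d\Psi_i$ that they contain, we obtain
\[
\vol\Big(g_x|_{T_xV}+\sum_i(d\Psi_i)^2\Big)^2=\sum_{L:\ \xi_L(x)\ne0}|\xi_L(x)|^2\,\vol\big(g_x|_{\ker D\Psi_L(x)}\big)^2.
\]
The set $V_{L,z}=\{x\in V:\Psi_L(x)=z,\ \xi_L(x)\ne0\}$ is a Nash submanifold of dimension $k-|L|$ and bounded complexity, or is empty. By the coarea formula and \eqref{nash},
\[
\int_{\{\xi_L\ne0\}}|\xi_L|\vol\big(g_x|_{\ker D\Psi_L}\big)\,d\cH^k
=\int_{[-1,1]^{L}}\int_{V_{L,z}}\vol\big(g_x|_{T_xV_{L,z}}\big)\,d\cH^{k-|L|}\,dz\lesssim1.
\]
Summing over $L$ proves the lemma.
\end{proof}

\section{Two inequalities for the osculating flag}\label{flag}

Let $S^\circ$ be the set of $u\in S$ with $\dim O_j(u)=d_1+\dots+d_j$ for all $j$. It is open in $S$, and the $O_j$ are smooth bundles over it. Outside $S^\circ$ every admissible determinant vanishes, and hence so do all our weights. A linear form $\ell$ annihilates $O_j(u)$ exactly when $\ell(u'-u)=O(|u'-u|^{j+1})$ for $u'\in S$ near $u$. This is a first-order condition, so $S^\circ$ and the bundles $O_j$ have bounded complexity.

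Fix $u\in S^\circ$. Let $W_j$ be the Euclidean orthogonal complement of $O_{j-1}(u)$ in $O_j(u)$, and let $F_j(v_1,\dots,v_j)$ be the orthogonal projection of $D^j\Phi(t)(v_1,\dots,v_j)$ to $W_j$. By the chain rule, the symmetric multilinear map $F_j:(T_uS)^j\to W_j$ does not depend on $\Phi$. Given bases $a^1,\dots,a^j$ of $T_uS$ and a word $I=(i_1,\dots,i_j)$, write $F_I=F_j(a^1_{i_1},\dots,a^j_{i_j})$. Define $J_j\ge0$ by
\begin{equation}\label{defJ}
J_j(a^1,\dots,a^j)^2=\sum_{I_1,\dots,I_{d_j}}\big|F_{I_1}\wedge\dots\wedge F_{I_{d_j}}\big|^2=d_j!\,\det\Big(\sum_IF_IF_I^*\Big).
\end{equation}
All words here have length $j$, and the determinant is taken on $W_j$. The function $J_j$ is symmetric in its arguments and homogeneous of degree $d_j$ in each. The last expression shows that it is unchanged if one of the bases is multiplied on the right by an orthogonal $k\times k$ matrix.

For two bases $a$ and $b$, let
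\[
\Delta(a,b)=\prod_{j=1}^mJ_j(a,\dots,a,b),\qquad D^I_{a,b}\Phi=D^j\Phi(t)(a_{i_1},\dots,a_{i_{j-1}},b_{i_j}).
\]
For an admissible tuple, the matrix with columns $D^{I_1}_{a,b}\Phi,\dots,D^{I_d}_{a,b}\Phi$ is block triangular in any basis adapted to the flag $O_1\subset\dots\subset O_m$. Therefore
\begin{equation}\label{mixeddet}
\Delta(a,b)^2=\sum_{(I_1,\dots,I_d)\ \text{admissible}}\det\big(D^{I_1}_{a,b}\Phi,\dots,D^{I_d}_{a,b}\Phi\big)^2.
\end{equation}
In particular $\Delta(a)=\Delta(a,a)$, so $\Delta(a)$ does not depend on $\Phi$.

Now let $g$ be any scalar product on $\R^d$, and let $\Pi_j(u)$ be the $g$-orthogonal projection onto $O_j(u)$. Define a quadratic form on $T_uS$ by
\[
\gamma^g_u(v)=\sum_{j=1}^{m-1}\|\partial_v\Pi_j(u)\|_g^2,
\]
where $\|\cdot\|_g$ is the Hilbert--Schmidt norm associated to $g$. It depends continuously on $(u,g)$. In a $g$-orthonormal basis of $\R^d$, the matrix entries of the $\Pi_j$ are smooth semialgebraic functions from $S^\circ$ to $[-1,1]$. Their complexity is bounded independently of $g$, and $\gamma^g$ is the sum of the squares of their differentials.

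\begin{lemma}\label{upper}
Let $a,b$ be bases of $T_uS$ with $\gamma_u^g(a_i)\le1$ and $g(b_i,b_i)\le1$ for all $i$. Then $\Delta(a,b)\le C_d/\vol g$.
\end{lemma}

\begin{proof}
Let $1\le j<m$ and let $X$ be a smooth local section of $O_j$. Put $X'=(1-\Pi_{j-1})X$, with $\Pi_0=0$. The difference $X-X'$ is a section of $O_{j-1}$. That bundle is locally framed by derivatives of $\Phi$ of order less than $j$, so $\partial_v(X-X')\in O_j$. Differentiating $\Pi_jX'=X'$ then gives
\[
(1-\Pi_j)\partial_vX=(1-\Pi_j)\partial_vX'=(\partial_v\Pi_j)X'.
\]
Hence
\[
|(1-\Pi_j)\partial_vX|_g\le\gamma_u^g(v)^{1/2}\,|(1-\Pi_{j-1})X|_g.
\]
Apply this with $v=a_i$ and $X=D^I_{a,b}\Phi$, keeping the directions of differentiation constant in the parameter domain. Starting from $|b_i|_g\le1$, induction on $j$ shows that
\[
|(1-\Pi_{j-1})D^I_{a,b}\Phi|_g\le1\qquad\text{whenever }|I|=j\le m.
\]
In a $g$-orthonormal basis adapted to the flag, each matrix in \eqref{mixeddet} is thus block triangular, and the columns of its diagonal blocks have length at most $1$. By Hadamard's inequality its determinant in that basis is at most $1$ in absolute value. In the standard basis it is therefore at most $1/\vol g$.
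\end{proof}

For the lower bound we introduce a second weight on $S^\circ$, in which the factors of $\Delta$ are minimised separately:
\[
\iota_j(u)=\inf_{|c|=1}J_j(c,\dots,c),\qquad\rho^\flat(u)=\Big(\prod_{j=1}^m\iota_j(u)\Big)^{k/Q}.
\]
We set $\rho^\flat=0$ outside $S^\circ$. By homogeneity, $J_j(c,\dots,c)\ge\iota_j|c|^{jd_j/k}$ for every basis $c$.

\begin{lemma}\label{lower}
Let $a,b$ be bases of $T_uS$.
\begin{itemize}
\item[(a)] If $a$ and $b$ are orthonormal for two scalar products which both dominate the Euclidean one, then
\[
\big(\Delta(a,b)\Delta(b,a)\big)^{\theta/2}\ge\rho_\theta(u)\,|a|^{1/2}|b|^{1/2}.
\]
\item[(b)] In all cases, $\Delta(a,b)^{k/Q}\ge\rho^\flat(u)\,|a|^{1-d/Q}|b|^{d/Q}$.
\end{itemize}
\end{lemma}

\begin{proof}
Multiplying $a$ and $b$ on the right by orthogonal matrices changes neither the hypotheses nor the conclusions. By the singular value decomposition we may thus assume that $b_i=\lambda_ia_i$ with $\lambda_i>0$. Let $c^s$ be the basis $(\lambda_i^sa_i)_i$, so that $|c^s|=|a|^{1-s}|b|^s$. Consider
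\[
\phi_j(s_1,\dots,s_j)=\log J_j(c^{s_1},\dots,c^{s_j}).
\]
It is finite because the values of $F_j$ span $W_j$. By the first expression in \eqref{defJ}, $e^{2\phi_j}$ is a sum of exponentials of linear functions with nonnegative coefficients. So $\phi_j$ is convex. It is also symmetric.

For (a), convexity gives
\[
\phi_j(0,\dots,0,1)+\phi_j(1,\dots,1,0)\ge2\phi_j(\tfrac12,\dots,\tfrac12).
\]
Summing over $j$, we get $\Delta(a,b)\Delta(b,a)\ge\Delta(c^{1/2})^2$. The vectors of $c^{1/2}$ have Euclidean length $(|a_i||b_i|)^{1/2}\le1$, so $\Delta(c^{1/2})^\theta\ge\rho_\theta(u)|c^{1/2}|$.

For (b), average over the cyclic permutations of $(0,\dots,0,1)$ to get $\phi_j(0,\dots,0,1)\ge\phi_j(\frac1j,\dots,\frac1j)$. Hence
\[
J_j(a,\dots,a,b)\ge\iota_j|c^{1/j}|^{jd_j/k}=\iota_j\,|a|^{(j-1)d_j/k}|b|^{d_j/k}.
\]
Multiply over $j$, using $\sum(j-1)d_j=Q-d$ and $\sum d_j=d$.
\end{proof}

\section{$\frac1p+\frac1q=1$}\label{dual}

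The first part of the argument is shared with the next section. We may assume that $S\subseteq[-1,1]^d$. Indeed, when $\frac1p-\frac1q=\frac kQ$, the operator norms of convolution with $\rho\,\cH^k|_S$ and $\rho^\flat\cH^k|_S$ are unchanged if $S$ is dilated. The sets $r^{-1}(S\cap(-r,r)^d)$ have bounded complexity, and we can let $r\to\infty$ by monotone convergence.

Let $1<p,q<\infty$. Let $f,h\ge0$ be bounded Borel functions with compact support and $\|f\|_p=\|h\|_{q'}=1$. Apply Lemma \ref{vis} to $f^p$ and to $h^{q'}$. After changing $f$ and $h$ on null sets, we obtain fields $g$ and $g'$ as in \eqref{field} with
\[
\vol g_y=f(y)^p,\qquad\vol g'_x=h(x)^{q'}\qquad\text{for all }x,y\in\R^d.
\]
Let $\Omega$ be the set of $(y,u)\in\R^d\times S^\circ$ with $f(y)>0$ and $h(y+u)>0$. We write $x=y+u$, and give $\Omega$ the measure
\[
d\lambda=dy\,d\cH^k(u)=dx\,d\cH^k(u).
\]
At each point of $\Omega$ define two scalar products on $T_uS$ by
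\[
\mathsf A(v)=g'_x(v,v)+\gamma_u^{g_y}(v)+|v|^2,\qquad
\mathsf B(v)=g_y(v,v)+\gamma_u^{g'_x}(v)+|v|^2.
\]
Put $\alpha=\vol\mathsf A$ and $\beta=\vol\mathsf B$. These are Borel functions on $\Omega$.

Fix $y$ with $f(y)>0$. Then $g_y$ is a single scalar product, independent of $u$. Apply Lemma \ref{crofton} to the field $g'$ on $V=y+S^\circ$. For the functions $\Psi_i$ take the coordinates of $u$ and the matrix entries of the $g_y$-orthogonal projections onto the $O_j(u)$. We find that the integral of $\alpha$ in $u$ is $O(1)$, uniformly in $y$. In the same way, for fixed $x$ we use the field $g$ on $x-S^\circ$ and find that the integral of $\beta$ in $u$ is $O(1)$. Therefore
\begin{equation}\label{integrals}
\int_\Omega f(y)^p\alpha\,d\lambda\lesssim1,\qquad\int_\Omega h(x)^{q'}\beta\,d\lambda\lesssim1.
\end{equation}

At a given point of $\Omega$, let $a$ be an orthonormal basis for $\mathsf A$ and $b$ one for $\mathsf B$. Then $|a|=1/\alpha$ and $|b|=1/\beta$. We have $\gamma_u^{g_y}(a_i)\le1$ and $g_y(b_i,b_i)\le1$. Likewise $\gamma_u^{g_x'}(b_i)\le1$ and $g'_x(a_i,a_i)\le1$. So Lemma \ref{upper} applies twice and gives
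\begin{equation}\label{pointwise}
\Delta(a,b)\lesssim f(y)^{-p},\qquad\Delta(b,a)\lesssim h(x)^{-q'}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{second}]
Here $q'=p$ and $1-\frac{p\theta}2=\frac p2$. By Lemma \ref{lower}(a) and \eqref{pointwise},
\[
\rho_\theta(u)\lesssim\big(f(y)h(x)\big)^{-p\theta/2}(\alpha\beta)^{1/2}.
\]
Hence
\[
f(y)h(x)\rho_\theta(u)\lesssim\big(f(y)^p\alpha\big)^{1/2}\big(h(x)^p\beta\big)^{1/2}.
\]
The integral of the left-hand side over $\Omega$ is $\int(f*(\rho_\theta\cH^k|_S))\,h$. By the Cauchy--Schwarz inequality and \eqref{integrals}, it is $O(1)$. The theorem follows by duality and monotone convergence.
\end{proof}

\section{$\frac1q=1-\frac dQ$}\label{vertex}

\begin{proposition}\label{flat}
For any type admitted by $S$, convolution with $\rho^\flat\cH^k|_S$ is bounded from $L^p$ to $L^q$ for $(\frac1p,\frac1q)$ on the closed segment $[P,P^*]$. The norm is bounded in terms of $d$ and $N$.
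\end{proposition}

\begin{proof}
Let $(\frac1p,\frac1q)=P^*$, so that $\frac1p-\frac kQ=1-\frac dQ$ and $\frac1{q'}=\frac dQ$. We keep the notation of Section \ref{dual}. By Lemma \ref{lower}(b) and the first inequality in \eqref{pointwise},
\[
\rho^\flat(u)\lesssim f(y)^{-pk/Q}\alpha^{1-d/Q}\beta^{d/Q}.
\]
Hence
\[
f(y)h(x)\rho^\flat(u)\lesssim\big(f(y)^p\alpha\big)^{1-d/Q}\big(h(x)^{q'}\beta\big)^{d/Q}.
\]
H\"older's inequality and \eqref{integrals} give the estimate at $P^*$. The adjoint operator is conjugate to the original one under $x\mapsto-x$, so the estimate also holds at $P$. The rest of the segment follows by interpolation.
\end{proof}

For the standard type $\rho^\flat=\rho$, by Lemma \ref{equal} below. Theorem \ref{main} is therefore a special case of Proposition \ref{flat}.

\begin{remark}
Take $g$ Euclidean in Lemma \ref{upper}, and combine it with Lemma \ref{lower}(b) and with Lemma \ref{crofton} for the zero field. For the standard type this gives
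\[
\int_S\rho^{Q/(Q-d)}\,d\cH^k\le C(d,N).
\]
For hypersurfaces this is the bound on the total absolute curvature. Applied to all unimodular images of $S$, it is the testing condition of \cite[Theorem 1]{GT} at $P$, which gives another route to Theorem \ref{main}.
\end{remark}

\section{Proofs of the corollaries}\label{cors}

\begin{proof}[Proof of Corollary \ref{sharp}]
In (a), the second quantity is controlled by the first by Lemma \ref{box}. The third is controlled by the second by Lemma \ref{maximal}. The first is controlled by the third by Theorem \ref{main} or Theorem \ref{second}.

In (b), the measure $\mu_S|_K$ is finite, so the operator is bounded for $p=q$. Interpolation with Theorem \ref{main} gives all of $\cT$. Lemma \ref{ball} gives the converse.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complex}]
By cell decomposition, $\{L\ne0\}$ is, up to a null set, a union of boundedly many open semialgebraic sets of bounded complexity on each of which $\Gamma$ is an embedding. Let $S$ be the image of one of them. The space $O_j$ is the complex span of $\Gamma',\dots,\Gamma^{(j)}$, so $S$ admits the type $(2,\dots,2)$. Here $k=2$, $d=2n$ and $Q=n(n+1)$, and $[P,P^*]$ is the segment in the statement. By Lemma \ref{holo} below, the measure in question is at most $\rho^\flat\cH^2$ on $S$. Proposition \ref{flat} completes the proof.
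\end{proof}

\begin{proof}[Proof of Corollary \ref{tdi}]
Necessity is Lemma \ref{box}. For sufficiency, we may multiply the $\varphi_i$ by constants so that $S=\Phi((-1,1)^k)$ lies in $[-1,1]^d$.

Let $d_j$ be the number of components of degree $j$. The span in the statement is closed under differentiation, so these numbers form a type. The derivatives of $\Phi$ of order $j$ at the origin span the coordinate subspace belonging to the components of degree $j$. Translation invariance gives $\Phi(t+s)=\Phi(t)+L_t\Phi(s)$ with $L_t$ unipotent. Thus $S$ admits this type, and $\Delta(D\Phi(t)v)$ does not depend on $t$. By Lemma \ref{maximal}, $\theta\le k/Q$.

Let $v$ be a basis of $\R^k$ with $|v_i|\le1$, and repeat the first part of the proof of Lemma \ref{maximal} with $t=0$ and $\delta=1/k$. The Taylor expansion has no remainder, and every nonzero determinant comes from an admissible tuple. So $\Phi(B(0,1/k))$ lies in a parallelepiped of volume $O(\Delta(D\Phi(0)v))$. The hypothesis on $\sigma$ now gives
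\[
|\det v|\lesssim\Delta(D\Phi(0)v)^\theta=\Delta(D\Phi(t)v)^\theta.
\]
Since $\Phi$ parametrises a graph, for $a=D\Phi(t)v$ and $t\in(-1,1)^k$ we have $|v_i|\le|a_i|$ and $|a|\lesssim|\det v|$. Hence $\rho_\theta\gtrsim1$ on $S$, and Theorem \ref{second} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mixed}]
Let $\delta_rt=(r^{\kappa_1}t_1,\dots,r^{\kappa_k}t_k)$, and let $K$ be the closure of $[-1,1]^k\setminus\delta_{1/2}[-1,1]^k$. Let $\mathcal A_j$ be the part of $\mathcal A$ with $t\in\delta_{2^{-j}}K$. On $\Phi(K)$ we have $\sigma\lesssim\mu_S$, so $\mathcal A_0$ is bounded on all of $\cT$ by Corollary \ref{sharp}(b). A change of variables gives
\[
\|\mathcal A_j\|_{L^p\to L^q}=2^{-j(|\kappa|-W(1/p-1/q))}\|\mathcal A_0\|_{L^p\to L^q}.
\]
These norms are summable over $j\ge0$ if $\frac1p-\frac1q<\frac{|\kappa|}W$. If $\frac1p-\frac1q>\frac{|\kappa|}W$ they are unbounded, and then so is $\mathcal A$, by positivity. Lemma \ref{ball} excludes the points outside $\cT$.
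\end{proof}

\section{A relation between the two weights}

It is clear that $\rho^\flat\le\rho$. We used the following two comparisons in the other direction.

\begin{lemma}\label{equal}
For the standard type, $\rho^\flat=\rho$.
\end{lemma}

\begin{proof}
Let $u\in S^\circ$ and $j<m$. We show that $J_j(c,\dots,c)$ takes the same value on all bases with $|c|=1$. Fix one such basis. It identifies $F_j$ with a linear map $F:(\R^k)^{\otimes j}\to W_j$, and $J_j(c,\dots,c)^2=d_j!\det(FF^*)$. The map $F$ factors through the orthogonal projection onto the space of symmetric tensors, which has dimension $d_j$. So $\det(FF^*)$ is the square of the determinant of the restriction of $F$ to that space.

Replacing $c$ by $cM$, with $\det M=\pm1$, replaces $F$ by $FM^{\otimes j}$. The operator $M^{\otimes j}$ commutes with the projection and has determinant $\pm1$ on the symmetric tensors. Hence $\det(FF^*)$ is unchanged. Only the factor $J_m$ of $\Delta(c)$ can therefore vary, and
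\[
\inf_{|c|=1}\Delta(c)=\prod_{j=1}^m\iota_j.\qedhere
\]
\end{proof}

\begin{lemma}\label{holo}
Let $\Gamma$ be a holomorphic embedding of an open subset of $\C$ in $\C^n$, with $L\ne0$. For the type $(2,\dots,2)$,
\[
\rho^\flat(\Gamma(z))\,|\Gamma'(z)|^2\ge|L(z)|^{4/(n(n+1))}.
\]
\end{lemma}

\begin{proof}
Let $w_j$ be the projection of $\Gamma^{(j)}$ to $W_j$ and $r_j=|w_j|$, so that $\prod r_j=|L|$. Let $a=(c_1\Gamma',c_2\Gamma')$, where $c_1,c_2\in\C$ span a parallelogram of area $s>0$. Then $|a|=sr_1^2$. We may assume that $|c_1|\ge|c_2|$, so that $|c_1|^2\ge s$. The vectors
\[
F_j(a_1,\dots,a_1,a_1)=c_1^jw_j,\qquad F_j(a_1,\dots,a_1,a_2)=c_1^{j-1}c_2w_j
\]
span a parallelogram of area $|c_1|^{2(j-1)}sr_j^2\ge s^jr_j^2$. Taking $|a|=1$, we get $\iota_j\ge r_j^2r_1^{-2j}$. Hence $\prod\iota_j\ge|L|^2r_1^{-Q}$ with $Q=n(n+1)$. Raising this to the power $2/Q$ proves the lemma.
\end{proof}

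Since $|\Gamma'|^2$ is the Jacobian of $\Gamma$, this is the comparison of measures needed for Corollary \ref{complex}.

\end{document}
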